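\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}
\usepackage[letterpaper]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\ii}{\sqrt{-1}}
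\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}
\numberwithin{equation}{section}

\begin{document}
\title[Components of the moduli space of complex six-spheres]{Connected components of the moduli space of complex six-spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Viaclovsky obtained complex structures on $S^6$ by using logarithmic transformations of coprime orders $3k$ and $4l$ in the Alp\"oge--Claude construction. We prove that for each pair $(k,l)$ these structures, with their parameter continued to its maximal range, fill out an entire connected component of the moduli space of complex structures on $S^6$, and that this component is a punctured disc. Every Kuranishi space is smooth of dimension one, and for a fixed value of the parameter the translation vectors give exactly $2kl$ different complex structures.
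\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
The complex six-spheres of Alp\"oge--Claude \cite{AC} fiber over $\PP^1$ with complex $2$-tori as general fibers. In Engel's description \cite{Engel}, the tori are built from a rational elliptic surface and depend on a small parameter $u\neq0$. A Mumford degeneration is inserted over $\infty$, and logarithmic transformations of orders $3$ and $4$ are made over $0$ and $1$. Viaclovsky \cite[Theorem~1.1]{Log} proved that these orders may be replaced by any coprime pair $3k,4l$. If the translation vectors of the logarithmic transformations are admissible, in the sense of \eqref{adm} below, the resulting threefold $X_{3k,4l}(u)$ is again diffeomorphic to $S^6$. He also proved that this threefold determines $(k,l)$, and that its Kuranishi space has dimension at least one.

The first three questions of \cite[Section~1.1]{Log} ask how these families lie in the moduli space, whether $u$ accounts for all small deformations, and whether the translation vectors affect the complex structure. We answer all three, and find every complex manifold which can be reached from $X_{3k,4l}(u)$ by deformation.

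\begin{theorem}\label{main}
There is a constant $R>0$ such that, for all positive integers $k,l$ with $\gcd(3k,4l)=1$, the family of complex six-spheres $X_{3k,4l}(u)$ continues to the range $0<|u|<R$. Let $\cM_{k,l}$ be the set of biholomorphism classes obtained from all such $u$ and all admissible translation vectors.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Formula \eqref{wdef} defines a bijection
\[
 w:\cM_{k,l}\longrightarrow\{0<|w|<1\},\qquad w^{2kl}=u/R.
\]
For fixed $u$, the translation vectors give exactly $2kl$ biholomorphism classes. The sets $\cM_{k,l}$ are pairwise disjoint, and two of these threefolds are bimeromorphic only if they are biholomorphic.
\item Every $X\in\cM_{k,l}$ has $h^1(X,T_X)=1$. Its Kuranishi space is smooth of dimension one, with $w$ as a coordinate.
\item Every compact complex manifold which is deformation equivalent to a member of $\cM_{k,l}$ belongs to $\cM_{k,l}$. Thus $\cM_{k,l}$ is a connected component of the moduli space of complex structures on $S^6$, and $w$ is a homeomorphism from this component to the punctured disc.
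\end{enumerate}
\end{theorem}

Here deformation equivalence is generated by smooth proper holomorphic families over connected bases. The moduli space is the space of integrable complex structures, with the $C^\infty$ topology, modulo diffeomorphisms. The triangulation used in the Mumford degeneration is fixed throughout.

The main point is (iii). Part (ii) shows only that $\cM_{k,l}$ is open. In a limit the fibration could acquire base points, and its special fibers could collide or change type. There is no K\"ahler class with which to control this. We use instead the rationality of the Mumford fiber, Alexander duality in $S^6$, and the rigidity of compact torus actions.

\begin{remark}
To our knowledge Theorem~\ref{main} is new even for $k=l=1$. In that case the range of the parameter appears in \cite[Remark~6.4]{AC}, and Chen \cite{Chen} showed that the family contains uncountably many biholomorphism classes. Katzarkov--Lee--Lupercio--Meersseman--Verjovsky \cite{KLLMV} computed Dolbeault cohomology and plurigenera for the spheres of \cite{AC,Log}, and distinguished infinitely many of them bimeromorphically. The bundle computations in Lemmas~\ref{bundles} and~\ref{direct} are close to computations in \cite{AC,KLLMV,Combs}, and we include them in the orbifold form that we need. By Theorem~\ref{main}, none of the structures of Kuranishi dimension at least two in \cite{Two,Combs}, and none of those of algebraic dimension zero in \cite{K3}, is a deformation of any $X_{3k,4l}(u)$.
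\end{remark}

\subsection{Questions}
Two natural problems are left open.
\begin{enumerate}
\item We do not address the fourth question of \cite{Log}, which concerns other rational elliptic surfaces. Do the corresponding families also form whole components?
\item Do the one-point blow-ups of the members of $\cM_{k,l}$ form a whole deformation class of complex structures on the smooth manifold $\PP^3$?
\end{enumerate}

\subsection{Outline}
Section~\ref{back} recalls the construction in terms of periods and determines the range of $u$. In Section~\ref{class} we prove (i), by a gluing argument in the style of Kodaira's theory of elliptic surfaces \cite{Kodaira}. In Section~\ref{small} we prove (ii). Section~\ref{large} contains the proof of (iii). The plan there is to extend the fibration to the limit and then identify its fibers, as Catanese did for principal torus bundles over curves of genus at least two \cite{Cat04}. His fibrations have no singular fibers and their bases carry holomorphic one-forms, so the individual steps here are different.

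\section{Background}\label{back}

Let $z$ be the coordinate on $\PP^1$ and put $U=\PP^1\setminus\{0,1,\infty\}$. For $i\in\{0,1,\infty\}$, let $\Delta_i$ be a small disc about $i$, with coordinate $q$ centered at $i$, and let $\Delta_i^*$ be the punctured disc. Put $m_0=3k$ and $m_1=4l$, where $\gcd(m_0,m_1)=1$.

For $z\in U$, Engel's torus is $M_z^\times/\langle u\phi\rangle$. The group $M_z^\times$ is an extension of an elliptic curve $S_z$ by $\CC^\times$ which does not depend on $u$. The map $u\phi$ is a fixed translation $\phi$ composed with multiplication by $u\in\CC^\times$; see \cite[Section~2]{Engel}. Let $\Lambda$ denote the first homology of the torus, and also the corresponding local system on $U$. By \cite[Lemma~2.1]{Log}, it has a basis $(\delta,a,b,d)$ in which the monodromies are
\begin{align}\label{amat}
 A_0=\begin{pmatrix}1&-1&0&2\\0&-1&-1&6\\0&1&0&0\\0&0&0&1\end{pmatrix},\
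 A_1=\begin{pmatrix}1&0&1&-3\\0&0&1&0\\0&-1&0&6\\0&0&0&1\end{pmatrix},\
 A_\infty=\begin{pmatrix}1&0&0&1\\0&1&1&0\\0&0&1&0\\0&0&0&1\end{pmatrix}.
\end{align}
Their orders are $3,4,\infty$. The class $\delta$ is the circle in $\CC^\times$, and generates the invariants of $\Lambda$. The covector $\psi=d^\vee$ is invariant, with kernel $\pi_1(M_z^\times)$. The local invariants are
\[
 \Lambda^{A_i}=\ZZ\delta\oplus\ZZ u_i\quad(i=0,1),\qquad K:=\Lambda^{A_\infty}=\ZZ\delta\oplus\ZZ a,
\]
where $u_0=d+2a+2b$ and $u_1=d+3a+3b$. Define
\[
 \cN_i=\sum_{j=0}^{m_i-1}A_i^j\quad(i=0,1),\qquad \Theta\lambda=\lambda+\psi(\lambda)\delta .
\]

\begin{lemma}\label{lattice}
The following hold.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\Lambda/(A_i-I)\Lambda\cong\ZZ^2$ for $i=0,1$, and $(A_0-I)\Lambda+(A_1-I)\Lambda=\Ker\psi$.
\item $\cN_0\Lambda=\ZZ\, k\delta\oplus\ZZ\, m_0u_0$ and $\cN_1\Lambda=\ZZ\,2l\delta\oplus\ZZ\, m_1u_1$.
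\item The automorphisms of the local system $\Lambda$ are the maps $\pm\Theta^j$, $j\in\ZZ$.
\end{enumerate}
\end{lemma}

\begin{proof}
From \eqref{amat}, $(A_0-I)\Lambda=\langle a+b,\delta+3a\rangle$ and $(A_1-I)\Lambda=\langle a+b,\delta+2a\rangle$. This gives (a), and shows that $\cN_i\Lambda$ is generated by $\cN_ia$ and $\cN_id$. We have $\cN_0a=-k\delta$, $\cN_1a=-2l\delta$ and $\cN_id=m_iu_i$, which gives (b).

An automorphism $g$ preserves $\ZZ\delta$ and $\Ker\psi$. On $\Ker\psi/\ZZ\delta$ the monodromies generate $SL_2(\ZZ)$, so after a change of sign $g$ is the identity there. Then $g-I$ maps $\Ker\psi$ equivariantly to $\ZZ\delta$. It therefore kills $(A_\infty-I)b=a$, $(A_1-I)a=-a-b$ and $(A_1-I)b=\delta+a-b$, which span $\Ker\psi$. Hence $(g-I)d$ is invariant, and $g$ is a power of $\Theta$. Conversely, $\Theta$ commutes with each $A_i$.
\end{proof}

\subsection{The periods}
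Fix a small real number $u_*>0$, and write the family with $u=u_*$ as $E/\Pi(\Lambda)$, where $E\to U$ is the bundle of Lie algebras. The vectors $\Pi(\delta),\Pi(a)$ form a local frame of $E$, and we write
\[
 \Pi(b)=\tau\,\Pi(a)+\mu\,\Pi(\delta),\qquad \Pi(d)=\mu'\,\Pi(a)+\beta\,\Pi(\delta).
\]
Here $\tau$ is the period of $S_z$, and $\im\tau>0$. We use three facts from \cite{Engel}.
\begin{enumerate}[label=(P\arabic*)]
\item For $i=0,1$, after the base change $q=s^{m_i}$ the family extends to a smooth family of tori over the $s$-disc $\widetilde\Delta_i$. The four functions extend holomorphically, with $\im\tau>0$ \cite[Proposition~3.1 and Corollary~3.3]{Engel}.
\item At $\infty$, the functions $\mu$, $\mu'$, $\tau-\frac{\log q}{2\pi\ii}$ and $\beta-\frac{\log q}{2\pi\ii}$ are holomorphic at $q=0$ \cite[Proposition~2.7]{Engel}.
\item Multiplying $u$ by $e^{2\pi\ii\,c}$ adds $c$ to $\beta$ and leaves $\tau,\mu,\mu'$ unchanged. This is immediate from the definition of $u\phi$.
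\end{enumerate}
Put $h=\im\beta-\im\mu\,\im\mu'/\im\tau$. Then $\Pi(d)\equiv \ii\,h\,\Pi(\delta)$ modulo the real span of $\Pi(\Ker\psi)$. So $h$ is single-valued on $U$, and the periods form a lattice exactly where $h\neq0$. By (P1), $h$ extends to a continuous nowhere zero function on $\CC$. By (P2), it tends to $+\infty$ at $\infty$. It therefore has a minimum $h_0>0$. For $c\in\CC$ define
\begin{align}\label{pic}
 \Pi_c(\lambda)=\Pi(\lambda)+(c-\ii\,h_0)\,\psi(\lambda)\,\Pi(\delta),\qquad R=u_*e^{2\pi h_0}.
\end{align}
By (P3), these are the periods belonging to $u=Re^{2\pi\ii\,c}$. They form a lattice over $z$ if and only if
\begin{align}\label{nondeg}
 h(z)-h_0+\im c\neq0.
\end{align}
This holds for all $z\in\CC$ precisely when $c$ lies in the upper half-plane $\HH$, that is, when $0<|u|<R$.

For $c\in\HH$ put $V_c=E/\Pi_c(\Lambda)$. We write $[e]$ for the image in $V_c$ of a section $e$ of $E$, and $\tr_\sigma$ for translation by a section $\sigma$ of $V_c$. A marked torus is determined by its \emph{period point}, the kernel of the map from $\Lambda\otimes\CC$ to its Lie algebra. For the fibers of $V_c$ this is the plane
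\begin{align}\label{plane}
 \big\langle\, b-\tau a-\mu\delta,\ \ d-\mu'a-(\beta+c-\ii\,h_0)\delta\,\big\rangle .
\end{align}

\subsection{The fillings}
Choose $v=(v_0,v_1)$ with $v_i=r_i\delta+n_iu_i\in\Lambda^{A_i}$. The translation vectors of \cite{Log} are $v_i/m_i$. We call $v$ \emph{admissible} if
\begin{align}\label{adm}
 \epsilon:=m_1n_0+m_0n_1=\pm1,
\end{align}
and we always assume this. For $i=0,1$, let $\cT_i\to\widetilde\Delta_i$ be the smooth family of tori with periods $\Pi_c$. The deck transformation over $s\mapsto e^{2\pi\ii/m_i}s$ extends to a fiberwise linear automorphism $\rho_i$ of $\cT_i$. The map $\tr_{[\Pi_c(v_i)/m_i]}\circ\rho_i$ generates a free action of $\ZZ/m_i$. The quotient is glued to $V_c$ by the map
\begin{align}\label{glue}
 \Psi_i(x)=x+\Big[\frac{\log s}{2\pi\ii}\,\Pi_c(v_i)\Big]
\end{align}
from the pullback of $V_c$ to $\cT_i$ \cite[Proposition~2.3]{Log}.

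At infinity, put $\TT=(K\otimes\CC)/K\cong(\CC^\times)^2$. By (P2), $V_c|_{\Delta_\infty^*}$ is a quotient of $\TT\times\Delta_\infty^*$ by $\Lambda/K$, where $\lambda$ acts through $q^{(A_\infty-I)\lambda}$ times a holomorphic map $\Delta_\infty\to\TT$. Take the $K$-periodic triangulation of $K\otimes\RR$ from \cite[Proposition~2.8]{Engel}; it is symmetric under $-1$. The cone over it defines a smooth toric threefold, and the Mumford filling is the quotient by $\Lambda/K$ of the part over $\Delta_\infty$. Changing $c$ multiplies the period of $d$ by a constant, so the size of $\Delta_\infty$ can be chosen locally uniformly in $c$. The filling has the following properties.
\begin{enumerate}[label=(M\arabic*)]
\item Its central fiber $F_\infty$ is a reduced irreducible normal crossing surface with three smooth rational double curves and two triple points. The normalization $\nu:P\to F_\infty$ is the del Pezzo surface of degree six, and the double locus pulls back to its anticanonical hexagon.
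\item The translation action of $\TT$ extends. The fixed points of its maximal compact subgroup are the triple points, and the closure of every $\TT$-orbit in $F_\infty$ contains one of them. At a triple point there are coordinates with $q=\zeta_1\zeta_2\zeta_3$ in which $\TT$ acts as the group of diagonal matrices of determinant one.
\item Any two holomorphic sections over $\Delta_\infty$ differ by $[e]$, with $e:\Delta_\infty\to K\otimes\CC$ holomorphic. The same holds with an additional parameter in a disc.
\end{enumerate}
To see (M3), note that a section avoids the critical points of $q$. Since $\Lambda/K$ permutes the toric boundary components transitively, two sections have lifts through the open orbit of the same component. These lifts differ by a holomorphic map to $\TT$, which has a logarithm.

Denote the resulting threefold by $f:X(c,v)\to\PP^1$; the multiplicities are left out of the notation. Its special fibers are $m_0F_0$, $m_1F_1$ and $F_\infty$. For fixed $v$, these threefolds form a smooth proper holomorphic family
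\[
 \cY\longrightarrow\PP^1\times\HH\longrightarrow\HH .
\]
For $\im c$ large they are the threefolds $X_{3k,4l}(u)$ of \cite{Log}, with the basis of $\Lambda$ transported along $c$. These are diffeomorphic to $S^6$ by \cite[Corollary~4.6]{Log}, and hence so is every $X(c,v)$. The set $\cM_{k,l}$ consists of their biholomorphism classes.

Finally, $\pi_1(V_c|_{\Delta_i^*})=\Lambda\rtimes_{A_i}\ZZ$, where the generator $x_i$ of $\ZZ$ is a positive loop in the zero section. By \cite[Proposition~3.1]{Log}, whose proof applies for every $c$, the kernel of the map to $\pi_1(f^{-1}(\Delta_i))$ is
\begin{align}\label{kernels}
 \langle(-v_i,m_i)\rangle\quad\text{for }i=0,1,\qquad K\times\ZZ\quad\text{for }i=\infty.
\end{align}

\subsection{Bundles on the base}
Let $B$ be the orbifold $\PP^1$ with points $p_0=0$ and $p_1=1$ of orders $m_0$ and $m_1$. We regard $X=X(c,v)$ as fibered over $B$, the map being $\cT_i\to\widetilde\Delta_i$ in the orbifold charts. The cohomology of a coherent sheaf on $B$ is that of its sheaf of invariant sections on $\PP^1$. For $\cO_B(j_0p_0+j_1p_1)$, the latter sheaf is
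\begin{align}\label{floor}
 \cO_{\PP^1}\big(\lfloor j_0/m_0\rfloor+\lfloor j_1/m_1\rfloor\big).
\end{align}
Since $m_0$ and $m_1$ are coprime, a line bundle on $B$ is determined by its degree. Write $\cO_B(n)$ for the one of degree $n/(m_0m_1)$. It has no nonzero sections if $n<0$. The vector field $z(z-1)\partial_z$ shows that $T_B=\cO_B(p_0+p_1)=\cO_B(m_0+m_1)$.

Extend $E$ to a vector bundle $\cE$ on $B$, using the Lie algebras of $\cT_i$ at $p_i$ and $K\otimes\cO$ at $\infty$. Sections of $\cE$ are vertical holomorphic vector fields on $X$. The orbifold charts and the toric charts give an exact sequence of vector bundles
\begin{align}\label{logseq}
 0\longrightarrow f^*\cE\longrightarrow T_X(-\log F_\infty)\longrightarrow f^*T_B(-\infty)\longrightarrow0 .
\end{align}

\begin{lemma}\label{bundles}
The bundle $\cE$ is an extension of $\cO_B(-kl)$ by $\cO_B$, and $H^1(B,\cE)=0$. Moreover,
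\[
 K_X\cong f^*\cO_B(N),\qquad N=kl-3k-4l\neq0 .
\]
\end{lemma}

\begin{proof}
The section $\Pi(\delta)$ of $\cE$ has no zeros, and the quotient by it is $\det\cE$. Over $B\setminus\{\infty\}$, the images of $\Pi(a)$ and $\Pi(b)$ span a lattice in this line bundle. The modular discriminant of this lattice is a nowhere zero section of $(\det\cE)^{-12}$ there, and by (P2) it has a simple zero at $\infty$. Thus $\det\cE$ has degree $-1/12$, and equals $\cO_B(-kl)=\cO_B(-kp_0+lp_1)$. By \eqref{floor} it has the cohomology of $\cO_{\PP^1}(-1)$, so $H^1(B,\cE)=0$.

Taking determinants in \eqref{logseq} gives the formula for $K_X$. If $N=0$, then $k$ divides $4l$, so $k=1$. But then $N=-3-3l$.
\end{proof}

\section{Biholomorphic classification}\label{class}

We attach to the data $(c,v)$ the number
\begin{align}\label{wdef}
 w(c,v)=\exp\Big(\frac{2\pi\ii}{2kl}\big(c+\epsilon\,(m_1r_0+m_0r_1)\big)\Big).
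\end{align}
There are two evident biholomorphisms,
\begin{align}\label{moves}
 X(c,v)\cong X(c,-v),\qquad X(c+1,v)\cong X(c,\Theta v).
\end{align}
The first is fiberwise inversion, which extends over $\infty$ by the symmetry of the triangulation. The second comes from the identity $\Pi_{c+1}=\Pi_c\circ\Theta$. They induce $-1$ and $\Theta$ on $\Lambda$. Both preserve $w$: the first changes the signs of $\epsilon$ and the $r_i$, while $\Theta$ replaces $r_i$ by $r_i+n_i$.

The invariant covector $\psi$ defines a smooth map $V_c\to\RR/\ZZ$. For a section $\sigma$ of $V_c$ over $\Delta_i^*$, let $\deg_i\sigma$ be the winding number about $i$ of its composition with this map. If $\sigma$ is defined on all of $U$, then $\sum_i\deg_i\sigma=0$.

\begin{lemma}\label{local}
Let $X=X(c,v)$ and $X'=X(c,v')$ have multiplicities $m_i$ and $m_i'$. Let $\sigma$ be a holomorphic section of $V_c$ over $\Delta_i^*$ such that $\tr_\sigma$ extends to a bimeromorphic map from $X|_{\Delta_i}$ to $X'|_{\Delta_i}$. If $i=\infty$, then $\deg_\infty\sigma=0$. If $i=0$ or $1$, then $m_i=m_i'$ and
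\[
 v_i-v_i'=\cN_i\lambda\quad\text{for some }\lambda\in\Lambda\text{ with }\psi(\lambda)=\deg_i\sigma .
\]
In particular, $\deg_i\sigma=0$ if $v=v'$.
\end{lemma}

\begin{proof}
On $\Lambda\rtimes\ZZ$, the translation fixes $\Lambda$ and sends $x_i$ to $\lambda x_i$ for some $\lambda$ with $\psi(\lambda)=\deg_i\sigma$. The fundamental group of a complex manifold is a bimeromorphic invariant, so the kernel \eqref{kernels} for $X$ is carried onto the one for $X'$. At infinity this gives $\lambda\in K\subset\Ker\psi$. For $i=0,1$, the generator $(-v_i,m_i)$ is sent to $(\cN_i\lambda-v_i,m_i)$, which must equal $(-v_i',m_i')$. The last statement follows from $\psi\circ\cN_i=m_i\psi$.
\end{proof}

\begin{lemma}\label{patch}
Let $X=X(c,v)$, and let $X'$ be a complex manifold with a holomorphic map to $\PP^1$. Suppose that there are biholomorphisms over the base
\[
 \Phi_U:X|_U\to X'|_U,\qquad \Phi_i:X|_{\Delta_i}\to X'|_{\Delta_i}\quad(i=0,1,\infty),
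\]
with $\Phi_i=\Phi_U\circ\tr_{\sigma_i}$ over $\Delta_i^*$. If $\sum_i\deg_i\sigma_i=0$, then $X\cong X'$.
\end{lemma}

\begin{proof}
Over an open set $W\subset U$, the smooth sections of $V_c$ modulo the images of smooth sections of $E$ form the group $H^1(W,\Lambda)$. Consider the exact sequence
\[
 H^1(U,\Lambda)\longrightarrow\bigoplus_iH^1(\Delta_i^*,\Lambda)\longrightarrow H^2_{\mathrm{cpt}}(U,\Lambda).
\]
By Poincar\'e duality and Lemma~\ref{lattice}(a), $\psi$ maps the last group isomorphically to $H^2_{\mathrm{cpt}}(U,\ZZ)=\ZZ$. Up to sign, the second arrow is then the sum of the degrees. So there is a smooth section $\sigma'$ of $V_c$ over $U$ having the class of $\sigma_i$ on each $\Delta_i^*$. Using cutoff functions, we may assume that $\sigma'=\sigma_i$ near $i$.

Applying $\bar\partial$ to local lifts of $\sigma'$ gives an $E$-valued $(0,1)$-form with compact support in $U$. Since $H^1(B,\cE)=0$, it equals $\bar\partial e$ for a smooth section $e$ of $\cE$, which is holomorphic near $0,1,\infty$. The section $\sigma=\sigma'-[e]$ is holomorphic on $U$, and near $i$ we have $\Phi_U\circ\tr_\sigma=\Phi_i\circ\tr_{-[e]}$. Now $\tr_{-[e]}$ is the time-one flow of a vertical holomorphic vector field, so it extends over the special fiber. Hence $\Phi_U\circ\tr_\sigma$ extends to a biholomorphism $X\to X'$.
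\end{proof}

\begin{theorem}\label{torelli}
Let $X=X(c,v)$ and $X'=X(c',v')$ have multiplicities $(3k,4l)$ and $(3k',4l')$. The following are equivalent.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $X$ and $X'$ are biholomorphic.
\item $X$ and $X'$ are bimeromorphic.
\item $(k,l)=(k',l')$ and $w(c,v)=w(c',v')$.
\end{enumerate}
\end{theorem}

\begin{proof}
Clearly (a) implies (b). Let $\Phi$ be a bimeromorphic map from $X$ to $X'$. We first show that it lies over the identity of $\PP^1$; for biholomorphisms this is in \cite[Proposition~4.7]{Log}. A surface in $X$ dominating $\PP^1$ would cut out a nonzero effective divisor on a smooth fiber. That divisor would have zero Chern class, since $H^2(X,\ZZ)=0$, which is impossible on a torus. So every meromorphic function on $X$ or $X'$ comes from the base, and $\Phi$ covers an automorphism of $\PP^1$. A torus contains no rational curves. Resolving indeterminacies therefore shows that $\Phi$ is biholomorphic over the set where both fibrations are smooth. The orders $3,4,\infty$ of the local monodromies now force the automorphism of $\PP^1$ to be the identity.

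By Lemma~\ref{lattice}(c) and \eqref{moves}, we may assume that $\Phi$ induces the identity on $\Lambda$. Then the planes \eqref{plane} agree, so $c=c'$ and $\Phi=\tr_\sigma$ for a holomorphic section $\sigma$ over $U$. Lemma~\ref{local} shows that the multiplicities agree and that
\begin{align}\label{equiv}
 v_i-v_i'=\cN_i\lambda_i\quad(i=0,1),\qquad \psi(\lambda_0)+\psi(\lambda_1)=0
\end{align}
for some $\lambda_0,\lambda_1\in\Lambda$. By Lemma~\ref{lattice}(b) and the coprimality of $m_0$ and $m_1$, the existence of such $\lambda_i$ is equivalent to
\[
 \epsilon=\epsilon',\qquad r_0\equiv r_0'\pmod k,\qquad r_1\equiv r_1'\pmod{2l}.
\]
By the Chinese remainder theorem, the two congruences together say that $m_1r_0+m_0r_1\equiv m_1r_0'+m_0r_1'$ modulo $2kl$. This proves (c).

Now assume (c). Taking $2kl$-th powers gives $c-c'\in\ZZ$, so by \eqref{moves} we may assume that $c=c'$ and $\epsilon=\epsilon'$. By the previous paragraph, \eqref{equiv} then holds for some $\lambda_i$. The vector $\lambda_i-(v_i-v_i')/m_i$ is killed by $\cN_i$, so it equals $(A_i-I)\kappa_i$ for some $\kappa_i\in\Lambda\otimes\QQ$. Put
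\[
 \sigma_i=\Big[\frac{\log q}{2\pi\ii\,m_i}\,\Pi_c(v_i-v_i')+\Pi_c(\kappa_i)\Big]\quad(i=0,1),\qquad\sigma_\infty=0 .
\]
Continuation around $i$ adds $\Pi_c(\lambda_i)$ to the expression in brackets. Thus $\sigma_i$ is a holomorphic section over $\Delta_i^*$ of degree $\psi(\lambda_i)$. By \eqref{glue}, the map $\Psi_i'\circ\tr_{\sigma_i}\circ\Psi_i^{-1}$ is translation by $[\Pi_c(\kappa_i)]$, which is holomorphic on all of $\cT_i$. So each $\tr_{\sigma_i}$ extends to a biholomorphism $X|_{\Delta_i}\to X'|_{\Delta_i}$. Lemma~\ref{patch}, with $\Phi_U$ the identity, gives (a).
\end{proof}

For fixed $v$, the function $w$ maps $\HH$ onto the punctured unit disc. For fixed $c$, the integer $m_1r_0+m_0r_1$ is arbitrary, so $w$ runs through all $2kl$-th roots of $u/R$. This proves Theorem~\ref{main}(i).

\section{Small deformations}\label{small}

Let $X=X(c,v)$, and let $\cQ=R^1f_*\cO_X$, regarded as a sheaf on the orbifold $B$.

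\begin{lemma}\label{direct}
The sheaf $\cQ$ is an extension of $\cO_B(-kl)$ by $\cO_B$.
\end{lemma}

\begin{proof}
Over $B\setminus\{\infty\}$ we have the Hodge sequence
\begin{align}\label{hodge}
 0\longrightarrow\cE^\vee\longrightarrow\Lambda^\vee\otimes\cO\longrightarrow\cQ\longrightarrow0 .
\end{align}
Let $C_1,C_2,C_3$ be the double curves of $F_\infty$. For $\mathcal A=\CC$ and for $\mathcal A=\cO$, there is the normal crossing resolution
\[
 0\longrightarrow\mathcal A_{F_\infty}\longrightarrow\nu_*\mathcal A_P\longrightarrow\bigoplus_j\mathcal A_{C_j}\longrightarrow\CC^2\longrightarrow0,
\]
whose last term is supported at the triple points. For both choices, $P$ and the $C_j$ have $H^0=\CC$ and $H^1=0$. Therefore
\[
 H^1(F_\infty,\cO)\cong H^1(F_\infty,\CC)=\Hom(\Lambda/K,\CC).
\]
By Grauert's base change theorem, $\cQ$ is locally free near $\infty$, with frame $b^\vee,\psi$.

A nonzero real class on a torus has nonzero $(0,1)$-part. So $\psi$ is a nowhere zero section of $\cQ$ over all of $B$, with quotient $\det\cQ$. Since $\det A_i=1$, sequence \eqref{hodge} trivializes $\det\cE^\vee\otimes\det\cQ$ away from $\infty$. Near $\infty$, the frame of $\cE^\vee$ dual to $\Pi(\delta),\Pi(a)$ maps to $\delta^\vee,a^\vee$ modulo $b^\vee,\psi$. Hence the trivialization extends, and $\det\cQ\cong\det\cE\cong\cO_B(-kl)$.
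\end{proof}

\begin{theorem}\label{kur}
We have $h^1(X,T_X)=1$, and the germ of $\cY\to\HH$ at $c$ is the Kuranishi family of $X$.
\end{theorem}

\begin{proof}
Applying vector fields to $q$ identifies $T_X/T_X(-\log F_\infty)$ with the Jacobian ideal in $\cO_{F_\infty}$. By (M1) this ideal is $\nu_*K_P$, whose $H^0$ and $H^1$ vanish. Hence $H^1(X,T_X)\cong H^1(X,T_X(-\log F_\infty))$.

For a vector bundle $\mathcal G$ on $B$, we have $H^0(X,f^*\mathcal G)=H^0(B,\mathcal G)$, and the Leray spectral sequence gives
\[
 0\longrightarrow H^1(B,\mathcal G)\longrightarrow H^1(X,f^*\mathcal G)\longrightarrow H^0(B,\mathcal G\otimes\cQ)\longrightarrow0 .
\]
First take $\mathcal G=T_B(-\infty)$. It has negative degree, and by \eqref{floor} it has the cohomology of $\cO_{\PP^1}(-1)$. With Lemma~\ref{direct} this gives $H^0(X,f^*\mathcal G)=H^1(X,f^*\mathcal G)=0$. Next take $\mathcal G=\cE$. The bundle $\cE\otimes\cQ$ has a trivial line subbundle, and the quotient is filtered by $\cO_B(-kl)$, $\cO_B(-kl)$ and $\cO_B(-2kl)$. By \eqref{logseq} and Lemma~\ref{bundles},
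\[
 H^1(X,T_X)\cong H^1(X,f^*\cE)\cong H^0(B,\cE\otimes\cQ)\cong\CC .
\]

In the local charts of $\cY$, the vector field $\partial/\partial c$ has lifts which preserve the map to $B$. Their differences define a class in $H^1(X,f^*\cE)$ which maps to the Kodaira--Spencer class of $\cY$. Its restriction to a smooth fiber of $f$ is the Kodaira--Spencer class of the corresponding family of tori. That class is nonzero, because the plane \eqref{plane} has nonzero derivative in $c$. So the Kodaira--Spencer map of $\cY$ is an isomorphism, and the completeness theorem \cite{KS} finishes the proof.
\end{proof}

Since $dw/dc\neq0$, this proves Theorem~\ref{main}(ii).

\section{Deformations in the large}\label{large}

Let $\pi:\cX\to\DD$ be a proper holomorphic submersion over a disc with coordinate $t$ and fibers $X_t$. Put
\[
 \DD'=\{t\in\DD \mid X_t\in\cM_{k,l}\}.
\]
By Theorem~\ref{kur}, this set is open, and locally over it $\cX$ is a pullback of $\cY$. We will prove that it is also closed.

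\begin{theorem}\label{closed}
If $0$ lies in the closure of $\DD'$, then $0\in\DD'$.
\end{theorem}

We assume the hypothesis from now on. All $X_t$ are then diffeomorphic to $S^6$. We may shrink $\DD$ about $0$ whenever convenient, since $\DD'$ remains a nonempty open set.

\subsection{Extending the fibration}
The space $\cX$ is homotopy equivalent to $S^6$. By the exponential sequence, $\Pic(\cX)$ and the groups $\Pic(X_t)$ are complex vector spaces, so roots of line bundles exist and are unique. Let $\cL$ be the $N$-th root of $K_{\cX/\DD}$, with $N\neq0$ as in Lemma~\ref{bundles}. For $t\in\DD'$, it restricts to $f^*\cO_B(1)$. Thus $\cL^{m_1}$, $\cL^{m_0}$ and $\cL^{m_0m_1}$ restrict to $\cO(F_0)$, $\cO(F_1)$ and $f^*\cO_{\PP^1}(1)$.

The direct images of these three bundles on $\DD$ are torsion-free, hence free, of ranks $1,1,2$. Choose bases $y_0$, $y_1$ and $(\xi,\xi')$, respectively. Each basis remains linearly independent on every $X_t$, since a section vanishing on a fiber is divisible by the local parameter. For $z\in\PP^1$, let $\cZ_z\subset\cX$ be the divisor $\xi=z\xi'$, where $\cZ_\infty$ is $\xi'=0$. Let $Z_{z,t}$ be its restriction to $X_t$. For $t\in\DD'$, the divisors $Z_{z,t}$ are the fibers of the torus fibration.

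No $\cZ_z$ contains a fiber of $\pi$, so each of its components maps onto $\DD$. The fibers over $\DD'$ have irreducible support, so $\cZ_z$ has irreducible support. The finite part of the Stein factorization of $\cZ_z\to\DD$ then has degree one. It follows that every $Z_{z,t}$ is nonempty and connected.

Let $\Sigma\subset\PP^1\times\DD$ be the set of $(z,t)$ for which $Z_{z,t}$ is singular or nonreduced. It is analytic by the proper mapping theorem, and it has exactly three points over each $t\in\DD'$. So its components which dominate $\DD$ have total degree three. Two of them are the graphs of the maps $z_0,z_1:\DD\to\PP^1$ determined by the members $y_0^{m_0}$ and $y_1^{m_1}$ of the pencil. The third has degree one, and is the graph of a holomorphic map $z_\infty$. After changing the basis $(\xi,\xi')$, we may assume that $z_\infty\equiv\infty$. Then $Z_{\infty,t}$ is the Mumford fiber for $t\in\DD'$.

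\begin{proposition}\label{fibration}
The support of $Z_{\infty,0}$ is irreducible. After shrinking $\DD$, the sections $\xi$ and $\xi'$ have no common zero.
\end{proposition}

\begin{proof}
Let $\mathcal P$ be the normalization of $\cZ_\infty$. Over $\DD'$ it is a smooth family of del Pezzo surfaces of degree six. The direct image of its reflexive anticanonical sheaf is therefore free of rank seven, and defines a meromorphic map from $\mathcal P$ to $\PP^6\times\DD$. This map is an embedding over $\DD'$, so it is bimeromorphic onto its image. Thus $\cZ_\infty\to\DD$ is bimeromorphic to a projective morphism. Every fiber of a proper morphism with this property is Moishezon \cite[Corollary~16]{Kollar}. So each irreducible component $Z$ of $Z_{\infty,0}$ is the image of a connected projective manifold $\widetilde Z$.

Let $Z'\neq Z$ be any irreducible surface in $X_0$. The canonical section of $\cO(Z')$ pulls back to a nonzero section of a line bundle on $\widetilde Z$. This bundle has zero Chern class, because $H^2(X_0,\ZZ)=0$. Hence the section has no zeros, and
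\begin{align}\label{disjoint}
 Z\cap Z'=\emptyset .
\end{align}
Since $Z_{\infty,0}$ is connected, its support is $Z$.

Suppose that the connected divisor $Z_{0,0}$ meets $Z$. By \eqref{disjoint}, its support is also $Z$. The divisor of the meromorphic function $\xi/\xi'$ on $X_0$ is then a multiple of $Z$. So this function or its reciprocal is holomorphic, hence constant, which contradicts linear independence. Thus there are no common zeros on $X_0$, nor on nearby fibers.
\end{proof}

We obtain a proper holomorphic map
\[
 F=(\xi/\xi',\pi):\cX\longrightarrow\PP^1\times\DD
\]
with fibers $Z_{z,t}$ and set of critical values $\Sigma$. By Sard's theorem, $\Sigma$ contains no line $\PP^1\times\{t\}$, so it consists of the three graphs and a discrete set. Every deformation of a complex torus is a complex torus \cite[Theorem~4.1]{Cat02}. As the complement of $\Sigma$ is connected, all fibers over it are tori.

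\subsection{The multiple fibers}
The next proof uses the differentiation trick familiar from the Mason--Stothers theorem \cite{Stothers}.

\begin{lemma}\label{apart}
We have $z_0(0)\neq z_1(0)$.
\end{lemma}

\begin{proof}
Suppose that the two points agree, and let $q$ be a local coordinate on $\PP^1$ there. Let $p$ be a smooth point of the reduction of $Z_{z_0(0),0}$. Choose coordinates $(\zeta_1,\zeta_2,\zeta_3,t)$ at $p$ in which this reduced fiber is $\zeta_1=t=0$. After trivializing $\cL$ and multiplying the $y_i$ by units, we have $y_i^{m_i}=q\circ F-q(z_i(t))$ near $p$. Differentiating with $\partial=\partial/\partial\zeta_1$ gives
\[
 m_0\,y_0^{m_0-1}\,\partial y_0=m_1\,y_1^{m_1-1}\,\partial y_1 .
\]
Since $z_0\not\equiv z_1$, the common zeros of $y_0$ and $y_1$ have codimension two, so these germs are coprime. Therefore $y_1$ divides $\partial y_0$, and $y_0$ divides $\partial y_1$. Let $o_i\geq1$ be the order of $y_i|_{X_0}$ along $\zeta_1=0$. We get $o_1\leq o_0-1$ and $o_0\leq o_1-1$, a contradiction.
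\end{proof}

We will twice use the following consequence of Cartan's linearization theorem.
\begin{enumerate}
\item[$(*)$] If a compact group acts by biholomorphisms on a complex manifold and preserves a holomorphic submersion $t$ to a disc, then its fixed locus is a complex submanifold on which $t$ is a submersion.
\end{enumerate}
Indeed, the tangent space of the fixed locus consists of the invariant vectors, and averaging a vector with $dt=1$ gives an invariant one.

\begin{lemma}\label{purity}
Let $g=(s,t)$ be a proper holomorphic map from a complex fourfold $\cW$ onto a bidisc, with two-dimensional fibers. Suppose that $t$ is a submersion, and that away from the origin $g$ is a smooth family of complex tori. Then $g$ is a smooth family of complex tori over the whole bidisc.
\end{lemma}

\begin{proof}
The punctured bidisc is simply connected, so the first homology groups of the tori form a constant lattice $\Gamma\cong\ZZ^4$. Each element of $\Gamma$ defines a vertical holomorphic vector field whose time-one flow is the identity. The central fiber has codimension two, so these fields extend to $\cW$ by Hartogs' theorem. They commute, and they are complete because $g$ is proper. Thus the compact torus $G=(\Gamma\otimes\RR)/\Gamma$ acts on $\cW$ by biholomorphisms preserving $g$. The action is free where $t\neq0$. Applying $(*)$ to the stabilizer of a point shows that it is free everywhere.

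The reduced central fiber $Z$ is connected, by Stein factorization. Its singular locus is $G$-invariant and has real dimension at most two, so it is empty. The orbits in $Z$ are then open, and $Z$ is a single orbit. Hence every fiber of $g$ is a single orbit. Take a small complex bidisc transverse to $Z$ at any given point. As $G$ is compact and acts freely, this bidisc meets each orbit at most once. So $g$ is injective on it, and hence biholomorphic onto an open set. Therefore $g$ is a submersion, and $Z$ is a torus.
\end{proof}

Lemma~\ref{purity} shows that $\Sigma$ has no isolated points. Now let $i\in\{0,1\}$, and suppose that $z_i(0)\neq\infty$. Over a neighborhood of $(z_i(0),0)$, the function $z-z_i(t)$ has divisor $m_i\operatorname{div}(y_i)$ on $\cX$. Its local $m_i$-th roots define an unramified cyclic cover $\cW_i$ of this part of $\cX$, which carries a function $s$ with $s^{m_i}=z-z_i(t)$. By Lemma~\ref{apart}, the critical values of $(s,t)$ near the origin lie on the line $s=0$. They do not fill this line, because for $t\in\DD'$ the cover is $\cT_i$. So they are isolated, and Lemma~\ref{purity} applies again. After shrinking, we conclude that
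\begin{align}\label{cover}
 (s,t):\cW_i\longrightarrow\widetilde\Delta_i\times\DD\quad\text{is a smooth family of tori.}
\end{align}

\begin{proposition}\label{distinct}
The points $z_0(0)$, $z_1(0)$ and $\infty$ are distinct.
\end{proposition}

\begin{proof}
Otherwise, by Lemma~\ref{apart}, exactly one of the first two points, say $z_i(0)$, is finite. Then $X_0\to\PP^1$ has just two special fibers. Both have irreducible support, by Proposition~\ref{fibration} and \eqref{cover}. Let $C$ be their union. Alexander duality in $S^6$ gives
\[
 H_1(X_0\setminus C;\ZZ)\cong H^4(C;\ZZ)\cong\ZZ^2 .
\]
On the other hand, $X_0\setminus C$ is a torus bundle over $\CC\setminus\{z_i(0)\}$. Moving a small circle about $z_i(0)$ to a nearby $t\in\DD'$ shows that its monodromy is conjugate to $A_i$. By Lemma~\ref{lattice}(a), its first homology is $\ZZ\oplus\Lambda/(A_i-I)\Lambda\cong\ZZ^3$. This is a contradiction.
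\end{proof}

After shrinking $\DD$ and changing the coordinate $z$, we may now assume that $z_0\equiv0$ and $z_1\equiv1$. Then $F$ is a smooth family of tori over $U\times\DD$, and \eqref{cover} holds for both $i=0$ and $i=1$.

\subsection{The triple points}
Let $K$ also denote the invariant sublattice of the first homology of the tori over $\Delta_\infty^*\times\DD$, and let $\TT=(K\otimes\CC)/K$ as before.

\begin{lemma}\label{charts}
The translation action of $\TT$ extends to $F^{-1}(\Delta_\infty\times\DD)$. The fixed locus of its maximal compact subgroup consists of two disjoint sections of $\pi$. After shrinking $\DD$, each of these has a coordinate neighborhood $\{|\zeta_1|,|\zeta_2|,|\zeta_3|<2\varepsilon\}\times\DD$ in which $q=\zeta_1\zeta_2\zeta_3$ and the action is diagonal as in \textup{(M2)}.
\end{lemma}

\begin{proof}
The elements of $K$ define vertical holomorphic vector fields on the complement of $\cZ_\infty$ in $F^{-1}(\Delta_\infty\times\DD)$. They extend across the part of $\cZ_\infty$ over $\DD'$. Since $\cZ_\infty$ is irreducible, they extend across all of it. Indeed, the vanishing of the negative Laurent coefficients propagates along its connected smooth locus, and Hartogs' theorem handles the rest. Their flows give the action of $\TT$.

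By $(*)$, the fixed locus of the compact subgroup is proper and submersive over $\DD$. By (M2), it is therefore a two-sheeted covering of $\DD$, contained in $\cZ_\infty$, and the weights along each sheet are those in (M2). Linearize the action at a fixed point in $X_0$, keeping $t$ as one coordinate. The invariant function $q$ then has the form $H(\zeta_1\zeta_2\zeta_3,t)$, with $H(0,t)=0$.

Let $H'$ be the derivative of $H$ in its first variable. If $H'(0,0)=0$, then $F$ is critical along the hypersurface $H'(\zeta_1\zeta_2\zeta_3,t)=0$. But the critical points of $F$ over $\Delta_\infty\times\DD$ form a proper analytic subset of the irreducible hypersurface $\cZ_\infty$, since the Mumford fibers are reduced. Hence $H'(0,0)\neq0$. So $q$ is $\zeta_1\zeta_2\zeta_3$ times an invariant unit, which we absorb into $\zeta_3$.
\end{proof}

\subsection{Identifying the limit}
Choose a small disc $\DD_*\Subset\DD'$, admissible data $v$, a holomorphic map $c:\DD_*\to\HH$, and an isomorphism of families
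\[
 \Phi_*:c^*\cY\longrightarrow\cX|_{\DD_*}.
\]
It commutes with the maps to $\PP^1$, because it respects the pencils and their three special members. We use it to identify the homology local system of $F$ over $U\times\DD$ with $\Lambda$.

\begin{lemma}\label{periods}
The map $c$ extends holomorphically to $c:\DD\to\HH$. The fiber of $F$ over $(z,t)\in U\times\DD$ has the same period point as the fiber of $V_{c(t)}$ over $z$.
\end{lemma}

\begin{proof}
Fix $z\in U$. As $c$ runs through $\CC$, the planes \eqref{plane} describe a projective line in the Grassmannian with one point removed. The missing plane contains the real vector $\delta$, so it is not the period point of a torus. The period map of $F$ on $\{z\}\times\DD$ sends $\DD_*$ into this line. Hence it sends all of $\DD$ into the line, and it avoids the missing point. This extends $c$ to a holomorphic function on $\DD$, which is independent of $z$ by the identity theorem.

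By \eqref{nondeg}, the function $h(z)-h_0+\im c(t)$ has no zeros on the connected set $U\times\DD$, so it is positive. Taking the infimum over $z$ gives $\im c\geq0$. Since $\im c>0$ on $\DD_*$, the minimum principle gives $\im c>0$ on $\DD$.
\end{proof}

Put $\cX'=c^*\cY$. We replace $\DD$ by a relatively compact subdisc containing $0$ and $\DD_*$, so that $\cX'$ has toric charts of uniform size. Call a biholomorphism from part of $\cX'$ to part of $\cX$ \emph{marked} if it lies over the identity of $\PP^1\times\DD$ and induces the identity on $\Lambda$. Where the fibers are smooth, Lemma~\ref{periods} shows that there is exactly one marked biholomorphism taking a given section of $\cX'$ to a given section of $\cX$. Any two marked biholomorphisms differ by a translation.

\begin{proposition}\label{localiso}
There are marked biholomorphisms $\Phi_U$ over $U\times\DD$, and $\Phi_i$ over $\Delta_i\times\DD$ for $i=0,1,\infty$.
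\end{proposition}

\begin{proof}
The space $U\times\DD$ is Stein and homotopy equivalent to a graph, so $H^1(U\times\DD,\cO(E)/\Lambda)=0$. Thus $F$ has a holomorphic section there, which gives $\Phi_U$.

Let $i=0$ or $1$. For the same reason, the family \eqref{cover} has a section. Taking it as origin identifies $\cW_i$ with the family $\cT_i$ belonging to $\cX'$, since the period points agree for $s\neq0$ and hence everywhere. The generator of the deck group of $\cW_i$ becomes $\tr_{[e]}\circ\rho_i$, where $e$ is a holomorphic section of the Lie algebra bundle over $\widetilde\Delta_i\times\DD$. Since the generator has order $m_i$,
\[
 \sum_{j=0}^{m_i-1}\rho_i^je=\Pi_c(\lambda)\quad\text{for some }\lambda\in\Lambda^{A_i}.
\]
A change of origin adds to $e$ a section of the form $e'-\rho_ie'$, and does not change $\lambda$. Adding a period to $e$ changes $\lambda$ by an arbitrary element of $\cN_i\Lambda$. So the class of $\lambda$ modulo $\cN_i\Lambda$ is independent of these choices, and restriction to $\DD_*$ shows that it is the class of $v_i$. We may therefore assume that $\lambda=v_i$. Then $e-\Pi_c(v_i)/m_i$ has average zero under $\rho_i$, so it has the form $e'-\rho_ie'$. After a change of origin, the deck action is the one defining $\cX'$. Passing to the quotients gives $\Phi_i$.

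It remains to treat $i=\infty$. Use $\Phi_*$ to match the two fixed sections of $\cX'$ with those of $\cX$, and number them by $j=1,2$. Take the charts of (M2) and Lemma~\ref{charts} about them, with the same $\varepsilon$ and with the coordinates ordered so that the weights agree. After shrinking $\Delta_\infty$, each chart contains the section $(\varepsilon,\varepsilon,q/\varepsilon^2)$ over $\Delta_\infty\times\DD$. Let $\Phi^{(j)}$ be the marked biholomorphism over $\Delta_\infty^*\times\DD$ which matches these sections in the $j$-th charts.

For $q\neq0$, the surface $\zeta_1\zeta_2\zeta_3=q$ in the polydisc is connected, and the vector fields from $K$ span its tangent spaces. Both $\Phi^{(j)}$ and the identity map of the charts preserve these fields, and they agree at one point of the surface. So they agree on the whole surface. Thus $\Phi^{(j)}$ extends as a local biholomorphism near the $j$-th fixed section.

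Write $\Phi^{(1)}=\Phi^{(2)}\circ\tr_\sigma$. Over $\DD_*$, each translation $\Phi_*^{-1}\circ\Phi^{(j)}$ takes one holomorphic section of the Mumford filling to another. By (M3), we have $\sigma=[e]$ there, for a holomorphic map $e:\Delta_\infty\times\DD_*\to K\otimes\CC$. The inclusion of $\Delta_\infty^*\times\DD_*$ in $\Delta_\infty^*\times\DD$ is a homotopy equivalence, so $e$ continues to a lift of $\sigma$ on the larger set. Its negative Laurent coefficients in $q$ vanish on $\DD_*$, hence on $\DD$. So $\tr_\sigma$ extends to an automorphism of the filling which fixes the triple points. Consequently, $\Phi^{(1)}$ extends near both fixed sections.

Now $\Phi^{(1)}$ is $\TT$-equivariant, and by (M2) every point of a Mumford fiber can be moved arbitrarily close to a triple point. Hence $\Phi^{(1)}$ extends to a local biholomorphism over all of $\Delta_\infty\times\DD$. It is proper, and bijective where $q\neq0$. It is therefore the required biholomorphism $\Phi_\infty$.
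\end{proof}

\begin{proof}[Proof of Theorem~\ref{closed}]
Write $\Phi_i=\Phi_U\circ\tr_{\sigma_i}$. The integer $\sum_i\deg_i\sigma_i$ does not depend on $t$, so we compute it at a point of $\DD_*$. There $\Phi_*=\Phi_U\circ\tr_\sigma$ for a section $\sigma$ over $U$. Translation by $\sigma_i-\sigma$ equals $\Phi_*^{-1}\circ\Phi_i$, so it extends over $\Delta_i$. By Lemma~\ref{local},
\[
 \sum_i\deg_i\sigma_i=\sum_i\deg_i\sigma=0 .
\]
Lemma~\ref{patch}, applied at $t=0$, now gives $X_0\cong X(c(0),v)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(iii)]
For any family over a disc, Theorems~\ref{kur} and~\ref{closed} show that $\DD'$ is empty or the whole disc. By resolution of singularities, any two points of a connected complex space are joined by a finite chain of holomorphic discs. So $\cM_{k,l}$ is closed under deformation equivalence. By Theorem~\ref{torelli}, all of its members occur in the single family $\cY$, so it is exactly one deformation class.

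By Kuranishi's theorem \cite{Kuranishi}, given a complex structure and a neighborhood of the base point of its Kuranishi space, every sufficiently close complex structure is isomorphic to a fiber over that neighborhood. Hence deformation classes are open in the moduli space, and so they are also closed. Together with Theorem~\ref{kur}, the same statement shows that $w$ is continuous on $\cM_{k,l}$. Its inverse is continuous because $\cY\to\HH$ is smoothly locally trivial. Thus $\cM_{k,l}$ is a connected component of the moduli space, and $w$ is a homeomorphism from it to the punctured disc.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AC}
Claude, under the direction of L.~Alp\"oge, \emph{The $(3,4,\infty)$ modular family of $2$-tori, completed at its three special points, is a complex structure on $S^6$}, manuscript, 2026, \url{https://alpo.ge/s6.pdf}.

\bibitem{Cat02}
F.~Catanese, \emph{Deformation types of real and complex manifolds}, arXiv:math/0111245.

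\bibitem{Cat04}
F.~Catanese, \emph{Deformations in the large of some complex manifolds, I}, arXiv:math/0307067.

\bibitem{Chen}
Z.~Chen, \emph{Conditional Oka complex structures of the six-sphere}, arXiv:2609.26706.

\bibitem{Engel}
P.~Engel, \emph{Complex structures on $S^6$}, arXiv:2609.38442.

\bibitem{KLLMV}
L.~Katzarkov, K.-S.~Lee, E.~Lupercio, L.~Meersseman, and A.~Verjovsky, \emph{Motivic barcodes of complex six-spheres}, arXiv:2612.21197.

\bibitem{Kodaira}
K.~Kodaira, \emph{On the structure of compact complex analytic surfaces, I}, Amer. J. Math. \textbf{86} (1964), 751--798.

\bibitem{KS}
K.~Kodaira and D.~C.~Spencer, \emph{A theorem of completeness for complex analytic fibre spaces}, Acta Math. \textbf{100} (1958), 281--294.

\bibitem{Kollar}
J.~Koll\'ar, \emph{Moishezon morphisms}, arXiv:2102.02614.

\bibitem{Kuranishi}
M.~Kuranishi, \emph{New proof for the existence of locally complete families of complex structures}, Proc. Conf. Complex Analysis (Minneapolis, 1964), Springer, 1965, 142--154.

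\bibitem{Stothers}
W.~W.~Stothers, \emph{Polynomial identities and Hauptmoduln}, Quart. J. Math. Oxford (2) \textbf{32} (1981), 349--370.

\bibitem{Two}
J.~Viaclovsky, \emph{A two-parameter family of complex structures on $S^6$}, arXiv:2609.33785.

\bibitem{Combs}
J.~Viaclovsky, \emph{Combs and complex structures on the six-sphere}, arXiv:2610.10451.

\bibitem{Log}
J.~Viaclovsky, \emph{Logarithmic transformations on the six-sphere}, arXiv:2610.39102.

\bibitem{K3}
J.~Viaclovsky, \emph{K3 surfaces and the six-sphere}, arXiv:2612.35660.

\end{thebibliography}
\end{document}
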